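# The trace of the Hecke category of a Coxeter group, and a conjecture of Gorsky and Neguț

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be any Coxeter group of finite rank, or any extended affine Weyl group. We show that the idempotent-completed derived trace of its category of Soergel bimodules has a semiorthogonal decomposition indexed by straight conjugacy classes. We compute the endomorphism algebra of the trace of every straight element. In affine type we construct parabolic induction on traces and identify each stratum with a length-zero stratum of a Levi subgroup. For $GL_n$ this proves the generation conjecture of Gorsky and Neguț and determines the Grothendieck group.

## 1. Introduction

Let $W=W_0\rtimes\Omega$, where $(W_0,S)$ is a Coxeter system of finite rank and $\Omega$ consists of the elements of length zero. We treat two cases, each with a faithful complex representation $V$.

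* **Coxeter case.** Here $\Omega=1$, $W$ is arbitrary, and $V$ is the space of linear functions on the complexification of Soergel's real reflection faithful representation.
* **Affine case.** Here $W=X_*\rtimes W_{\rm fin}$ for a reduced root datum, and $V$ is the space of affine functions on $X_*\otimes\mathbb C$. For $GL_n$ we have $W=\widetilde S_n$ and $V=\mathrm{span}(x_1,\dots,x_n,\delta)$.

Let $\mathcal H(W)$ be the dg category of bounded complexes of Soergel bimodules over $R=\mathrm{Sym}\,V$. Let $\Delta_w$ be the Rouquier complex of the positive lift $\sigma_w$ of $w$ to the braid group. Let $\mathcal T(W)$ be the idempotent-complete triangulated hull of the derived horizontal trace of $\mathcal H(W)$. Thus $\mathcal T(\widetilde S_n)$ is the category $\mathrm{Tr}(\mathrm{ASBim}_n)^{\rm Kar}$ of [GN].

### Previous results

Gorsky, Hogancamp and Wedrich [GHW] computed the endomorphisms of $\mathrm{Tr}\,\mathbf 1$. Gorsky and Wedrich [GW] showed that its summands generate $\mathcal T(S_n)$.

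Gorsky and Neguț [GN, Theorem 3.13] computed the endomorphisms of $\mathrm{Tr}\,\Delta_b$ for the length-zero elements $b=\omega^m\in\widetilde S_n$. They obtained an action of $S_{\gcd(m,n)}$, whose antisymmetric part they call $\bar E_{m,n}$. They conjectured [GN, Conjecture 1.5] that the objects
$$\bar E_{m_1,n_1}\star\dots\star\bar E_{m_k,n_k},\qquad \frac{m_1}{n_1}\le\dots\le\frac{m_k}{n_k},\quad \sum n_j=n,\tag{1}$$
generate $\mathcal T(\widetilde S_n)$ under cones and shifts, without taking summands. Their generation result stops before idempotent completion, and they leave open the construction of $\star$ on morphisms. Mackaay, Miemietz and Vaz [MMV] have since constructed a parabolic embedding in affine type A with values in the homotopy category.

Li, Nadler and Yun [LNY] gave a Newton semiorthogonal decomposition for the cocenter of a different category, the ungraded universal monodromic affine Hecke category. Their strata are colimits of categories of character sheaves. For decompositions on the coherent side see [BPT] and the work of Cautis, Pădurariu and Toda announced in [GN]. Bezrukavnikov, Losev and Ma [BLM] constructed symmetric group actions in a coherent model. To my knowledge none of these works settles the conjecture or treats general Coxeter groups. For Kac–Moody Weyl groups, a basis of the cocenter of the Hecke *algebra* was found only recently [HS].

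### New results

An element $b\in W$ is *straight* if $\ell(b^k)=k\ell(b)$ for all $k\ge0$. A conjugacy class $\mathcal O$ is straight if it contains such an element $b$, and we put $\ell(\mathcal O)=\ell(b)$. A *standard pair* $(I,b)$ consists of a straight $b$ and a subset $I\subset S$ with $W_I$ finite and $bIb^{-1}=I$.

Let $\mathcal T_{\mathcal O}\subset\mathcal T(W)$ be the thick subcategory generated by the grading shifts of the objects $\mathrm{Tr}\,\Delta_{ub}$, where $(I,b)$ is standard, $b\in\mathcal O$ and $u\in W_I$.

**Theorem A.** *Every object of $\mathcal T(W)$ is a finite iterated extension of objects of the categories $\mathcal T_{\mathcal O}$. If $\mathcal O\neq\mathcal O'$ and $\ell(\mathcal O)\ge\ell(\mathcal O')$, then $\mathrm{Hom}(\mathcal T_{\mathcal O},\mathcal T_{\mathcal O'})=0$.*

**Theorem B.** *Let $b$ be straight, with centralizer $W^b$. Put $V^b=\ker(1-b)$ and $V_b=\mathrm{coker}(1-b)$. Then*
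$$H^*\mathrm{End}(\mathrm{Tr}\,\Delta_b)\cong\big(\mathrm{Sym}\,V_b\otimes\textstyle\bigwedge V^b\big)\rtimes W^b .$$
*The (cohomological, internal) degrees of $W^b$, $V_b$, $V^b$ are $(0,0)$, $(0,2)$, $(-1,2)$.*

For $b=\omega^m$ with $m\ne0$, both spaces have dimension $\gcd(m,n)$ and we recover the computation of [GN]. For $m=0$ the variable $\delta$, which is set to zero there, survives.

**Theorem C.** *In the affine case, let $L=X_*\rtimes W_M$ for a standard Levi subgroup $M$. There is a monoidal dg quasi-functor $\iota:\mathcal H(L)\to\mathcal H(W)$, and hence an exact functor $\mathcal T(L)\to\mathcal T(W)$. For $GL_n$ it realizes $\star$.*

*If $M$ is the centralizer of the dominant Newton point of a straight class $\mathcal O$, then $\iota$ restricts to an equivalence $\mathcal T(L)_{[a]}\simeq\mathcal T_{\mathcal O}$. Here $a\in\mathcal O\cap L$ is the element of length zero in $L$ with that Newton point.*

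The straight classes of $\widetilde S_n$ correspond to sets of distinct slopes $m_i/n_i$ in lowest terms, with multiplicities $d_i\ge1$ such that $\sum n_id_i=n$.

**Theorem D.** *Let $W=\widetilde S_n$.*

1. *$\mathcal T_{\mathcal O}$ has a semiorthogonal decomposition into $\mathbb Z$ copies of $\mathrm{Perf}\,\mathbb C[\prod_i\widetilde S_{d_i}]$, permuted by the grading shift.*
2. *Conjecture 1.5 of [GN] holds: every object of $\mathcal T(\widetilde S_n)$ is a finite iterated extension of shifts of the objects (1).*
3. *Up to reordering factors of equal slope, the objects (1) form a $\mathbb Z[q^{\pm1}]$-basis of $K_0(\mathcal T(\widetilde S_n))$. Such an object is indecomposable if and only if its slopes are distinct.*

We do not construct the functor to the commuting stack asked for in [GN, Problem 1.1], and we do not address formality in Theorem B.

As in [GHW, GN], we simplify a bar complex using a semiorthogonal set of generators. The new point is to choose these generators according to $b$. They are versions of Wakimoto objects, related to the alcove walks of Ram and Görtz and to Dyer's twisted Bruhat orders. Theorems A and C are modelled on He's results for $p$-adic groups [He].

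## 2. Preliminaries

We write $(1)$ for the grading shift and $\langle\cdots\rangle$ for closure under cones and both shifts. Hom complexes include all internal degrees, and those of $\mathcal H=\mathcal H(W)$ are regarded as right $R$-modules. Morphisms in the triangulated category $\mathcal T(W)$ are classes of bidegree $(0,0)$.

### 2.1. Rouquier complexes

Put $B_s=R\otimes_{R^s}R(1)$ and $\nabla_w=\Delta_{w^{-1}}^{-1}$. Let $R_w$ be the standard bimodule, so that $\Delta_\omega=R_\omega$ for $\omega\in\Omega$. There are triangles
$$\Delta_s\to B_s\to\mathbf 1(1),\qquad \mathbf 1(-1)\to B_s\to\nabla_s.\tag{2}$$
The *crossing change* $\Delta_s\to B_s\to\nabla_s$ has cone $[\mathbf 1(-1)\xrightarrow{\alpha_s}\mathbf 1(1)]$. Hence $\Delta_x\Delta_s\in\langle\Delta_x,\Delta_{xs}\rangle$, and similarly on the left.

We use two known facts. Rouquier complexes satisfy the braid relations [Ro]. Moreover, $\mathrm{Hom}(\Delta_x,\nabla_y)$ is quasi-isomorphic to $R$ if $x=y$ and is acyclic otherwise [LW]. In the affine case these facts follow from [ARV], because for faithful $V$ the diagrammatic and bimodule categories agree [Ab].

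The complex $F_\beta$ of a braid $\beta$ has cohomology only in degree $0$. This cohomology is a shifted standard bimodule, and we choose a generator $e_\beta$. If $\beta$ and $\gamma$ commute, there is a homotopy equivalence
$$\mathrm{can}:F_\beta F_\gamma\to F_\gamma F_\beta,\qquad e_\beta\otimes e_\gamma\mapsto e_\gamma\otimes e_\beta,$$
unique up to homotopy.

**Lemma 2.1.** (a) *$\mathrm{Hom}(\Delta_x,\Delta_y)$ is acyclic unless $x\le y$. It is always an iterated extension of complexes $R(k)[-i]$ with $i\ge0$.*

(b) *If $X,Y$ are products of Rouquier complexes and Soergel bimodules, the kernel of $H^0\mathrm{Hom}(X,Y)\to\mathrm{Hom}(H^0X,H^0Y)$ is $R$-torsion.*

*Proof.* By (2) and induction, $\Delta_y$ is an iterated extension of objects $\nabla_z(k)[-i]$ with $z\le y$ and $i\ge 0$. This gives (a). Over the fraction field of $R$, each $\Delta_s^{\pm1}$ becomes homotopy equivalent to its cohomology. This gives (b). ∎

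### 2.2. The trace

By definition [GHW], $\mathrm{Hom}(\mathrm{Tr}X,\mathrm{Tr}Y)$ is the Hochschild complex
$$C(X,Y)=\bigoplus_{k\ge1}\ \bigoplus_{Z_1,\dots,Z_k}\mathrm{Hom}(XZ_k,Z_1Y)\otimes\mathrm{Hom}(Z_1,Z_2)\otimes\dots\otimes\mathrm{Hom}(Z_{k-1},Z_k)[k-1].$$
Composition is the shuffle product. A closed map $f:XZ\to ZY$ has a class $[Z,f]$. We write products from left to right, so that $[Z,f][Z',f']=[ZZ',(1\otimes f')(f\otimes1)]$. The algebra in Theorem B is isomorphic to its opposite, so this convention is harmless.

We use the following standard properties of traces and Hochschild homology.

* **(T1)** $\mathrm{Tr}$ is exact, and $\mathrm{Tr}(XY)\cong\mathrm{Tr}(YX)$.
* **(T2)** Consider the subcomplex in which all $Z_i$ lie in a given set of objects. Its homology does not change if the set is enlarged by cones, shifts and summands.
* **(T3)** Suppose $\phi:Z\to Z'$ intertwines $f$ and $f'$ up to homotopy. Then the induced map $f''$ on the cone satisfies $[\mathrm{Cone}\,\phi,f'']=[Z',f']-[Z,f]$.

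The assignment $\gamma\mapsto[\gamma]:=[F_\gamma,\mathrm{can}]$ is a homomorphism from the centralizer of $\beta$ to $\mathrm{Aut}(\mathrm{Tr}F_\beta)$. It is compatible with simultaneous conjugation of $\beta$ and $\gamma$.

**Lemma 2.2.** *In an idempotent-complete triangulated category, a semiorthogonal family of thick subcategories generates a thick subcategory under extensions.*

*Proof.* It suffices to treat two subcategories with $\mathrm{Hom}(\mathcal A,\mathcal B)=0$. Let $A\to X_1\oplus X_2\to B$ be a triangle with $A\in\mathcal A$ and $B\in\mathcal B$. The functor $\mathrm{Hom}(-,X_i)|_{\mathcal A}$ is represented by a summand $A_i$ of $A$, and $A=A_1\oplus A_2$. The cones of $A_i\to X_i$ are then summands of $B$. ∎

### 2.3. Conjugacy classes

Let $T$ be the set of reflections, also called *walls*. The two sides of $r\in T$ are $\{x:rx>x\}$ and $\{x:rx<x\}$. Exactly $\ell(x^{-1}y)$ walls separate $x$ from $y$.

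We use the following theorem of He–Nie [HN] in the affine case and of Marquis [Ma] in the Coxeter case. Every element can be brought to minimal length in its $W_0$-conjugacy class by steps $x\mapsto sxs$ that do not increase length. Any two elements of minimal length in the class are strongly conjugate; in particular, their positive lifts are conjugate braids.

**Lemma 2.3.** *Each $\mathrm{Tr}\,\Delta_x$ lies in $\langle\mathrm{Tr}\,\Delta_{ub}:(I,b)\text{ standard},\ u\in W_I\rangle$.*

*Proof.* If $\ell(sxs)=\ell(x)$, the braids $\sigma_x$ and $\sigma_{sxs}$ are conjugate. If $\ell(sxs)<\ell(x)$, then
$$\mathrm{Tr}\,\Delta_x\cong\mathrm{Tr}(\Delta_s\Delta_{xs})\in\langle\mathrm{Tr}\,\Delta_{xs},\mathrm{Tr}\,\Delta_{sxs}\rangle .$$
By induction on length, it remains to find one element $ub$ of minimal length in each class. We recall the geometric argument from the same sources.

Let $x$ have minimal length. It acts on the Davis complex, or on $X_*\otimes\mathbb R$ in the affine case. Let $\Lambda$ be a fixed point or an axis of $x$. A wall not containing $\Lambda$ meets it at most once, so we may choose $p\in\Lambda$ lying on no such wall. The stabilizer $P$ of $p$ in $W_0$ is then normalized by $x$. The chambers containing $p$ form a coset $gW_I$, with $P=gW_Ig^{-1}$ finite. Take $g$ minimal in this coset, so that no wall of $P$ separates $1$ from $g$.

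Write $g^{-1}xg=ub$ with $u\in W_I$ and $b$ minimal in $W_Ib$. Then $bIb^{-1}=I$. The walls separating $g$ from $gb^k$ are those strictly separating $p$ from $x^kp$. Hence $b$ is straight.

A wall of $P$ separates $g$ from $xg$ if and only if it separates $1$ from $x$. The other walls separating $g$ from $xg$ cross $\Lambda$ between $p$ and $xp$, so they lie in distinct infinite $\langle x\rangle$-orbits. Only finitely many walls of such an orbit separate $1$ from $g$. Each such wall therefore separates $x^{-N}$ from $x^N$ for $N\gg0$, and so one of its translates separates $1$ from $x$. Thus $\ell(ub)\le\ell(x)$. ∎

## 3. Oriented galleries

An *orientation* $o$ chooses a *source side* of each wall. We require that for any finite set of walls, some $c\in W$ lies on all their source sides.

A gallery is a sequence of steps $x\to xs$, crossing the wall $xsx^{-1}$, and steps $x\to x\omega$ with $\omega\in\Omega$. Record $\sigma_s$ when a step leaves a source side, $\sigma_s^{-1}$ when it enters one, and $\omega$ for a step of the second kind. A gallery from $x$ to $y$ then gives the braid
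$$\beta_o(x,y)=\sigma_{c^{-1}x}^{-1}\,\sigma_{c^{-1}y},$$
for any $c$ on the source sides of the walls crossed. This braid is therefore independent of the gallery. Also $\beta_{go}(gx,gy)=\beta_o(x,y)$.

Put $j_w=\beta_o(1,w)$ and $J_w=F_{j_w}$. By (2), $J_wB_s\in\langle J_w,J_{ws}\rangle$, so the $J_w$ generate $\mathcal H$.

Call a subgroup $L\subset W$ *adapted* to $o$ if:

* $1$ lies on the source side of every wall of $T_L=T\cap L$;
* $L$ preserves $o$ on $T\setminus T_L$.

By Dyer's theory of reflection subgroups [Dy], $L=L_0\rtimes\Omega_L$, where $(L_0,S_L)$ is a Coxeter system with set of reflections $T_L$. The length $\ell_L(x)$ counts the walls of $T_L$ separating $1$ from $x$. If $x<y$ in the Bruhat order of $L$, then $x<y$ in $W$.

**Lemma 3.1.** *Let $x\in L$ and $y\in W$. Suppose no wall of $T_L$ separates both $1$ from $x$ and $x$ from $xy$. Then $j_xj_y=j_{xy}$. In particular this holds if $y\in L$ and $\ell_L(xy)=\ell_L(x)+\ell_L(y)$.*

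*Proof.* We have $j_y=\beta_{xo}(x,xy)$. The orientations $xo$ and $o$ differ exactly on the walls of $T_L$ separating $1$ from $x$. A minimal gallery from $x$ to $xy$ crosses none of them. ∎

Let $b$ be straight. The sequence $(b^k)_{k\in\mathbb Z}$ crosses each wall at most once. Define $o_b$ by taking as source the side containing $b^{-N}$ for $N\gg0$. For this orientation, and $N\gg0$ depending on $w$,
$$j_w=\sigma_b^{-N}\sigma_{b^Nw}.$$
The exponent sum of this braid is $h(w)=\ell(b^Nw)-N\ell(b)$.

**Lemma 3.2.** *The group $L_b=\bigcup_{k\ge1}W^{b^k}$ is adapted to $o_b$, and $\ell_{L_b}(b)=0$.*

*Proof.* If $r\in T$ commutes with $b^k$, then $b^{2k}$ preserves both sides of $r$. The side containing $b^i$ is then periodic in $i$, hence constant. This proves the first condition and $\ell_{L_b}(b)=0$.

Let $x$ commute with $b^k$. Then $xo_b$ and $o_b$ differ on the walls separating $b^{-kN}$ from $b^{-kN}x$ for all large $N$. There are at most $\ell(x)$ such walls, and $b^k$ permutes them. So they lie in $L_b$. ∎

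For a standard pair $(I,b)$ we have $W_I\subset L_b$, so every $b^k$ is minimal in $W_Ib^k=b^kW_I$. Hence $j_x=\sigma_x$ for $x\in W_I\cup W_Ib$.

## 4. Proof of Theorem A

Let $(I,b)$ and $(I',b')$ be standard pairs with $\ell(b)\ge\ell(b')$. Put $X=\Delta_{ub}$ and $Y=\Delta_{u'b'}$, with $u\in W_I$ and $u'\in W_{I'}$. Use the orientation $o_b$.

Left multiplication by $b$ permutes the finite double cosets $D=W_IwW_{I'}$. So $D$ contains a unique element $\hat w$ maximizing $h$, and $b^N\hat w$ is the longest element of $b^ND$ for $N\gg0$. Call $D$ *good* if $b\hat w=\hat wb'$.

For $E\subset W$, let $C_E\subset C(X,Y)$ be the subcomplex in which each $Z_i$ is some $J_w$ with $w\in E$. By (T2), $C_W\simeq C(X,Y)$.

**Proposition 4.1.** *If $E$ is a union of double cosets, the inclusion*
$$\bigoplus_{D\subset E\text{ good}}C_D\longrightarrow C_E$$
*is a quasi-isomorphism.*

*Proof.* Let $*$ be the Demazure product, which is associative and monotone for the Bruhat order. Write $w_I$ for the longest element of $W_I$. The longest element of $W_IzW_{I'}$ is $w_I*z*w_{I'}$. Fix $v,w\in W$ and take $N\gg0$.

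Suppose that $\mathrm{Hom}(J_v,J_w)$ is not acyclic. Multiplying by $\Delta_b^N$ and using Lemma 2.1 gives $b^Nv\le b^Nw$, hence $b^N\hat v\le b^N\hat w$. Thus
$$h(\hat v)\le h(\hat w),\quad\text{with equality only if }\hat v=\hat w.\tag{3}$$

Next suppose that $\mathrm{Hom}(XJ_v,J_wY)$ is not acyclic. Put $m=(b^N\hat w)*b'$. Since $b'*w_{I'}=w_{I'}*b'$, we have $w_I*m*w_{I'}=m$. Moreover
$$\Delta_b^NXJ_v\in\langle\Delta_z:z\in W_Ib^{N+1}v\rangle,\qquad \Delta_b^NJ_wY\in\langle\Delta_z:z\le m\rangle.$$
So some $z\in W_Ib^{N+1}v$ satisfies $z\le m$, and therefore $b^{N+1}\hat v\le m$. Now $\ell(m)\le\ell(b^N\hat w)+\ell(b')$, with equality only if $m=b^N\hat wb'$. Thus
$$h(\hat v)+\ell(b)\le h(\hat w)+\ell(b'),\quad\text{with equality only if }b\hat v=\hat wb'.\tag{4}$$

Consider the summand of $C_E$ with $Z_i=J_{w_i}$, with its internal differential. If it is not acyclic, then (3) and (4) give
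$$h(\hat w_1)\le\dots\le h(\hat w_k)\le h(\hat w_1)+\ell(b')-\ell(b)\le h(\hat w_1).$$
Equality holds throughout, so all $w_i$ lie in one good double coset. The cokernel of our inclusion thus has an exhaustive increasing filtration by $k\ge1$ with acyclic quotients. It is therefore acyclic. ∎

If $b$ and $b'$ are not conjugate, there are no good cosets, so $C(X,Y)$ is acyclic. This is the vanishing in Theorem A. By Lemma 2.2, the iterated extensions of objects of the $\mathcal T_{\mathcal O}$ form a thick subcategory. By Lemma 2.3 it contains every $\mathrm{Tr}\,\Delta_x$, so it is all of $\mathcal T(W)$. ∎

## 5. Proof of Theorem B

Put $o=o_b$, $L=L_b$ and $A=H^*\mathrm{End}(\mathrm{Tr}\,\Delta_b)$. Proposition 4.1 with $I=I'=\emptyset$ gives
$$A=\bigoplus_{w\in W^b}A_w,\qquad A_w=H^*C_{\{w\}}.$$
For $w\in W^b$, the braid $j_w$ commutes with $j_b=\sigma_b$ by Lemma 3.1. Put $[w]=[j_w]\in A_w$.

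**Step 1: the summands.** Every Hom complex occurring in $C_{\{w\}}$ has cohomology $R$, concentrated in degree zero. By truncation we may replace it by this cohomology.

Hence $A_1=\mathrm{Tor}^{R\otimes R}(R,R_b)$ as an algebra. This is the homology of the Koszul algebra $R\otimes\bigwedge V$ with differential $v\mapsto v-b(v)$, which is $\mathrm{Sym}\,V_b\otimes\bigwedge V^b$.

Multiplication by $[w]$ on either side is a map $C_{\{1\}}\to C_{\{w\}}$ that is a quasi-isomorphism on each tensor factor. So $A_w=A_1[w]$. On $J_w$, right multiplication by $r\in R$ is homotopic to left multiplication by $w(r)$. Hence $[w]\xi=w(\xi)[w]$ for $\xi\in A_1$.

It remains to show that $[w][v]=[wv]$.

**Step 2: reduction to quadratic relations.** This follows Steinberg's description of fixed subgroups. The element $b$ permutes $S_L$ with finite orbits. If an orbit $O$ generates a finite group $L_O$, let $w_O\in W^b$ be its longest element.

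The right descent set in $S_L$ of any $w\in W^b$ is a union of orbits. If it contains $O$, then $L_O$ is finite and $w=w'w_O$ with $\ell_L$ additive. If it misses $O$ and $L_O$ is finite, then $\ell_L$ is additive on $ww_O$. So $W^b$ is generated by the $w_O$ and $W^b\cap\Omega_L$. By Lemma 3.1, the relation $[w][v]=[wv]$ holds for each of these generators $v$, provided that $[w_O]^2=1$.

**Step 3: the quadratic relation up to a scalar.** Put $z=w_O$, and let $T_O$ be the set of reflections in $L_O$. Fix a minimal gallery from $1$ to $z$. Signed by $o$, it gives $j_z$. Signed by $zo$, it gives $\beta_o(z,1)=j_z^{-1}$. The two signings differ exactly at the walls of $T_O$. Each of these is crossed once, positively for $o$. Changing these crossings gives a map $\phi:J_z\to J_z^{-1}$. We claim that
$$\mathrm{Cone}\,\phi\in\langle J_u:u\in L_O,\ u\ne z\rangle.\tag{5}$$

Consider any signed gallery starting at $1$ whose signs agree with $o$ outside $T_O$. Changing a crossing at $r\in T_O$ has a cone built from the word with that letter deleted. Deleting the letter reflects the rest of the gallery in $r$. Since $r$ preserves $o$ outside $T_O$, the shorter gallery is of the same kind. By induction on the number of letters, $\mathrm{Cone}\,\phi$ is built from objects $J_u$ where $u\in L_O$ is a proper subword of a reduced word for $z$. This proves (5).

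For $u$ as in (5) we have $b^Nu<b^Nz$ in $L$, hence in $W$. So $\mathrm{Hom}(J_z,J_u)$ is acyclic, and
$$\mathrm{Hom}(\Delta_bJ_z,J_z^{-1}\Delta_b)\simeq\mathrm{Hom}(J_z,J_z^{-1})\simeq R.$$
On $H^0$, the map $\phi$ is multiplication by a scalar multiple of $\prod_{r\in T_O}\alpha_r$. This product of positive roots is $b$-invariant, since $\ell_L(b)=0$. Thus $(\phi\otimes1)\circ\mathrm{can}$ and $\mathrm{can}\circ(1\otimes\phi)$ agree on $H^0$. By Lemma 2.1(b) they are homotopic.

By (T2), (T3) and (5), the class $[z]^{-1}-[z]$ comes from $C_{L_O\setminus\{z\}}$. The descent sets show that $L_O\cap W^b=\{1,z\}$. So by Proposition 4.1 this class lies in $A_1$. It has bidegree $(0,0)$, and hence $[z]^{-1}=[z]+\kappa$ for some $\kappa\in\mathbb C$.

**Step 4: the scalar vanishes.** Put $\Phi Z=Z\otimes_R\mathbb C$, a finite-dimensional complex. Inserting $e_b$ gives natural quasi-isomorphisms $\Phi Z\to\Phi(\Delta_bZ)$ and $\Phi Z\to\Phi(Z\Delta_b)$. We obtain maps of dg bimodules over $\mathcal H$,
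$$\mathrm{Hom}(\Delta_bZ,Z'\Delta_b)\to\mathrm{Hom}_{\mathbb C}(\Phi Z,\Phi(Z'\Delta_b))\xleftarrow{\ \sim\ }\mathrm{Hom}_{\mathbb C}(\Phi Z,\Phi Z').$$
Taking Hochschild homology and then the supertrace gives a linear map $\epsilon:A\to\mathbb C$.

For a braid $\gamma$ commuting with $\sigma_b$, the cohomology of $\Phi F_\gamma$ is the line spanned by $e_\gamma$ in degree zero, and $\mathrm{can}$ acts on it as the identity. So $\epsilon([\gamma])=1$. Applying $\epsilon$ to $[z]^{-1}=[z]+\kappa$ gives $\kappa=0$. ∎

## 6. Proof of Theorem C

Let $L=X_*\rtimes W_M$. Define an orientation $o_M$ as follows. On the walls of $L$, the source side contains $1$. Any other wall has the form $\alpha=k$, for a positive root $\alpha$ not in $M$, and its source side is $\alpha<k$.

On a finite set of walls, $o_M$ is realized by a sufficiently antidominant translation $c$ that is central in $M$. The group $L$ is adapted to $o_M$. In this section $j_w$ and $J_w$ refer to $o_M$, and $j_w^b$ refers to $o_b$. Call $g\in W$ *$L$-reduced* if no wall of $T_L$ separates it from $1$.

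### 6.1. The functor

For $r\in S_L$, choose an $L$-reduced $g$ adjacent to the wall $r$, so that $rg=gs$ with $s\in S$. Lemma 3.1 gives $j_rj_g=j_g\sigma_s$. Put $\mathbf B_r=J_gB_sJ_g^{-1}$. Its cohomology is $R\otimes_{R^r}R(1)$, and it satisfies (2) with $J_r$ in place of $\Delta_s$. For $x\in L$, normalize the internal grading of $J_x$ so that $H^0J_x\cong H^0\Delta_x^L$.

Let $\mathcal B\subset\mathcal H(W)$ be the full monoidal dg subcategory of words in the $\mathbf B_r$ and the $J_\omega$, for $\omega\in\Omega_L$. Each word has a *degree* in $\Omega_L$. The monoidal functor $H^0$ sends it to the corresponding Bott–Samelson bimodule for $L$.

**Lemma 6.1.** *For $X,X'\in\mathcal B$, the complex $\mathrm{Hom}(X,X')$ has no negative cohomology, and $H^0\mathrm{Hom}(X,X')\cong\mathrm{Hom}(H^0X,H^0X')$. If $X$ and $X'$ have the same degree, there is no positive cohomology either.*

*Proof.* The category $\mathcal B$ is closed under duals up to homotopy equivalence, so we may assume $X'=\mathbf 1$. Let $X$ have degree $\omega$. By (2) and Lemma 3.1, $X$ is an iterated extension of objects $J_x(k)$ with $x\in L_0\omega$. The same recursion expresses $H^0X\in\mathcal H(L)$ through the objects $\Delta^L_x(k)$, with the same multiplicities.

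We have $\mathrm{Hom}(J_x,\mathbf 1)\simeq\mathrm{Hom}(\Delta_{c^{-1}x},\Delta_{c^{-1}})$ up to a grading shift, for $c\in\Omega_L$ as above. By Lemma 2.1(a), $\mathrm{Hom}(X,\mathbf 1)$ has no negative cohomology and its $H^0$ is torsion-free. By Lemma 2.1(b), this $H^0$ injects into $\mathrm{Hom}(H^0X,R)$. If $\omega\ne1$, the target is zero and we are done.

Let $\omega=1$. For $1\neq x\in L_0$ we have $c^{-1}x>c^{-1}$, so $\mathrm{Hom}(J_x,\mathbf 1)$ is acyclic. So is $\mathrm{Hom}(\Delta_x^L,\mathbf 1)$. Only the terms with $x=1$ contribute on either side. Thus $\mathrm{Hom}(X,\mathbf 1)$ is concentrated in degree zero and has the same graded dimension as $\mathrm{Hom}(H^0X,R)$. The injection is therefore bijective. ∎

Truncating Hom complexes gives monoidal dg functors
$$\mathcal H(L)\xleftarrow{\ H^0\ }\tau_{\le0}\mathcal B\longrightarrow\mathcal H(W).$$
After passing to twisted complexes, the left arrow is a quasi-equivalence by Lemma 6.1. This defines $\iota$, and hence a functor on traces.

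The functor $\iota$ is fully faithful on each $\Omega_L$-component. It sends $\Delta_r^L$ to the fibre $J_r$ of $\mathbf B_r\to\mathbf 1(1)$, and hence sends $\Delta_x^L$ to $J_x$. The quasi-isomorphisms $X\leftarrow\tau_{\le0}X\to H^0X$ are natural on $\tau_{\le0}\mathcal B$ and compatible with products. So $\iota$ commutes monoidally with $H^0$ on Rouquier complexes. In particular it preserves the maps $\mathrm{can}$ and the classes $[\gamma]$.

For $L=\prod\widetilde S_{n_j}$, the external product over $\mathbb C[\delta]$ followed by $\iota$ defines
$$\star:\mathcal T(\widetilde S_{n_1})\times\dots\times\mathcal T(\widetilde S_{n_k})\to\mathcal T(\widetilde S_n).$$
On braids, $\iota$ preserves the generators $\sigma_i$ of the finite braid group of $M$. It also preserves the positive lifts $y_1^{\lambda_1}\cdots y_n^{\lambda_n}$ of dominant translations, and hence each $y_i$. So it agrees with the product $\star$ of [GN].

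### 6.2. The strata

The Newton point $\nu$ of $a\in W$ is defined by the condition that $a^N$ is the translation by $N\nu$ for suitable $N>0$.

**Lemma 6.2.** *Let $a\in\Omega_L$ have dominant Newton point $\nu$. Let $K\subset S_L$ be $a$-stable, with $L_K$ finite. Then there is an $L$-reduced $g$ such that $(g^{-1}Kg,g^{-1}ag)$ is a standard pair and*
$$j_g^{-1}j_xj_g=\sigma_{g^{-1}xg}\qquad(x\in L_K\cup L_Ka).$$

*Proof.* The vector $\nu$ is central in $M$. The map $p\mapsto ap-\nu$ has finite order and preserves the open face of type $K$ of the fundamental alcove of $L$. So it fixes a point $p$ of that face. After moving $p$ in a direction central in $M$, we may assume that it lies on no wall outside $T_L$.

Let $g\in W_0$ be the $L$-reduced alcove whose closure contains $p$. Then $g^{-1}Kg\subset S$. The walls separating $g$ from $a^kg$ are those separating $p$ from $p+k\nu$, so $g^{-1}ag$ is straight.

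By Lemma 3.1, $j_g^{-1}j_xj_g=\beta_{o_M}(g,xg)$. A wall separating $g$ from $xg$ either belongs to $T_L$ or separates $p$ from $p+\nu$. In both cases $g$ is on its source side, so this braid is the positive lift. ∎

Now let $\mathcal O$ be a straight class, $\nu$ its dominant Newton point, and $M$ the centralizer of $\nu$. For a straight $b\in\mathcal O$, choose $g$ carrying the Newton point of $b$ to $\nu$. Multiplying on the left by an element of $L_0$, we may take $g$ to be $L$-reduced. Then $gL_bg^{-1}=L$, and $a=gbg^{-1}$ lies in $\Omega_L$ by Lemma 3.2.

Any two elements $a$ obtained in this way are conjugate in $L$. They are equal because $L/L_0\cong\Omega_L$ is abelian. For the same reason, $a$ is the only straight element of $L$ in its $L$-conjugacy class $[a]$.

Since $gb^{-N}=a^{-N}g$, we have $g\,o_b=o_M$. With Lemma 3.1 this gives
$$j_x\,j_{g'}=j_g\,j^b_{g^{-1}xg'}\qquad(x\in L,\ g'\ L\text{-reduced}).\tag{6}$$

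If $(I,b)$ is standard, then $K=gIg^{-1}$ is an $a$-stable subset of $S_L$. By (6), $\sigma_{ub}$ is conjugate to $j_{gug^{-1}a}$ for $u\in W_I$. Together with Lemma 6.2, this shows that $\iota$ maps the generators of $\mathcal T(L)_{[a]}$ onto those of $\mathcal T_{\mathcal O}$, up to isomorphism and shift.

It remains to prove full faithfulness on generators. For $i=1,2$, take $u_i\in L_{K_i}$, take $g_i$ as in Lemma 6.2, and put $b_i=g_i^{-1}ag_i$. Apply Proposition 4.1 to the elements $g_i^{-1}u_iag_i$. Each set $g_1^{-1}L_0\omega g_2$, for $\omega\in\Omega_L$, is a union of double cosets. These sets contain all good cosets, because $W^a\subset L$. By (6), the substitution $Z\mapsto J_{g_1}ZJ_{g_2}^{-1}$ sends $J^{b_1}_{g_1^{-1}xg_2}$ to $J_x$. Therefore
$$\bigoplus_{\omega\in\Omega_L}C_{L_0\omega}(J_{u_1a},J_{u_2a})\longrightarrow C(J_{u_1a},J_{u_2a})$$
is a quasi-isomorphism.

Every Hom complex on the left is between images of objects in a single $\Omega_L$-component. So $\iota$ identifies the left side with $\mathrm{Hom}(\mathrm{Tr}\,\Delta^L_{u_1a},\mathrm{Tr}\,\Delta^L_{u_2a})$. ∎

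## 7. Proof of Theorem D

Let $W=\widetilde S_n$. By §6.2, the straight classes are represented by the elements
$$a=(\omega^{m_id_i})_i\in L=\prod_i\widetilde S_{n_id_i},$$
with $\gcd(m_i,n_i)=1$ and strictly decreasing slopes $m_i/n_i$. We have $W^a\subset L$. An affine permutation commuting with the shifts by $m_id_i$ and $n_id_i$ is one commuting with the shift by $d_i$, as in [GN, Lemma 3.12]. So
$$W^a=\prod_i\widetilde S_{d_i}=\mathbb Z^d\rtimes\Gamma,\qquad \Gamma=\prod_i S_{d_i},\quad d=\sum_i d_i.$$
The projection to $\Gamma$ is the action on the cycles of $a$ in $\mathbb Z/n$.

### 7.1. One object generates each stratum

**Lemma 7.1.** *Let $K\subset S_L$ be $a$-stable with $L_K$ finite, and let $B$ be a Soergel bimodule for $L_K$. Then $\Theta(B):=\mathrm{Tr}(BR_a)\in\mathcal T(L)$ is a summand of a finite sum of shifts of $\mathrm{Tr}R_a$.*

*Proof.* We ignore grading shifts. The group $L_K$ is a product of symmetric groups. The element $a$ rotates each affine Dynkin diagram, so any power of $a$ preserving a component of $K$ fixes it pointwise.

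*The case $B=B_{w_K}$.* Put $R'=R^{L_K}$ and $Z=R\otimes_{R'}R=B_{w_K}$. Let $\partial:R\to R'$ be the Demazure operator of $w_K$; it commutes with $a$. Let $p_i,p_i^*$ be homogeneous dual bases of $R$ over $R'$ for $\partial$.

Write $R=R'\otimes\mathsf H$, where $\mathsf H$ is the space of harmonic polynomials in the roots of $K$. It is a tensor product over the components of $K$, and $a$ permutes the factors. So $\mathrm{tr}(a|\mathsf H)$ is a product of dimensions, and is nonzero.

Identify $R_aZ^l$ with $Z^lR_a$ by applying $a$ to all tensor factors. A bimodule map $Z^{k+l}\to Z^{l+k'}$ then defines a morphism $[Z^l,\,\cdot\,]:\Theta(Z^k)\to\Theta(Z^{k'})$. Define
$$f_i(r_0\otimes r_1\otimes r_2)=r_0\partial(r_1)p_i\otimes r_2,\qquad g_i(r_0\otimes r_1)=r_0\otimes p_i^*\otimes r_1 .$$
These give morphisms $\Theta(Z)\to\Theta(\mathbf 1)\to\Theta(Z)$. The sum of the composites is $[Z^2,F]$, where
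$$F(r_0\otimes r_1\otimes r_2\otimes r_3)=\sum_i r_0\partial(r_1)p_i\otimes r_2\otimes p_i^*\otimes r_3 .$$

Decompose $Z^2=Z\otimes_{\mathbb C}\mathsf H$ along its middle factor, which is $r_2$ on both sides. Because of our identification, the morphism acts on $\mathsf H$ by $a$. Hence
$$[Z^2,F]=\mathrm{tr}(a|\mathsf H)\,[Z,(\eta\otimes1)\mu],$$
where $\eta(1)=\sum p_i\otimes p_i^*$ and $\mu(r_0\otimes r_1\otimes r_3)=r_0\partial(r_1)\otimes r_3$. The Hochschild relation moves $\eta$ around the trace:
$$[Z,(\eta\otimes1)\mu]=[\mathbf 1,\mu(1\otimes\eta)]=\mathrm{id}.$$
So the identity of $\Theta(Z)$ factors through a sum of copies of $\Theta(\mathbf 1)$.

*The general case.* We use descending induction on Kazhdan–Lusztig two-sided cells, in the manner of Lusztig, starting from the cell of $w_K$. Let $x$ lie in the two-sided cell $\mathbf c$. In type A, $\mathbf c$ contains some $w_{K'}$ with $K'\subset K$. If $\mathbf c$ is $a$-stable, we may and do choose $K'$ to be $a$-stable.

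The indecomposable bimodule $B_x$ is a summand of some $B'B_{w_{K'}}B_{w_{K'}}B''$. By (T1), $\Theta(B_x)$ is a summand of $\Theta(B_{w_{K'}}B'''B_{w_{a(K')}})$ for some $B'''$. Let $B_y$ be a summand of the last bimodule. If $y\notin\mathbf c$, the induction hypothesis applies to it.

If $y\in\mathbf c$, then $\mathbf c$ and $a(\mathbf c)$ are comparable, hence equal, so $a(K')=K'$. Comparable left (or right) cells inside one two-sided cell coincide. So $y$ lies in both the left and the right cell of $w_{K'}$. By Robinson–Schensted, $y=w_{K'}$, and the first case applies to $K'$. ∎

### 7.2. Removing summands

Put $P=\iota(\mathrm{Tr}R_a)=\mathrm{Tr}J_a$. By Lemma 7.1 and Theorem C, the objects $P(k)$ generate $\mathcal T_{\mathcal O}$ as a thick subcategory.

By Theorem B and (6), $H^*\mathrm{End}(P)$ vanishes in negative internal degrees. In internal degree zero it is $\mathbb C[W^a]$, with basis $[j_x]$, concentrated in cohomological degree zero. So the thick subcategories generated by the individual objects $P(k)$ are semiorthogonal, and each is equivalent to $\mathrm{Perf}\,\mathbb C[W^a]$. Lemma 2.2 now gives part 1 of Theorem D.

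For a finite-dimensional representation $U$ of $\Gamma$, put $P_U=\mathbb C[W^a]\otimes_{\mathbb C\Gamma}U$.

**Lemma 7.2.** *The modules $P_U$ generate $\mathrm{Perf}\,\mathbb C[W^a]$ under cones and shifts, and $U\mapsto P_U$ is an isomorphism on $K_0$. The module $P_U$ is indecomposable if and only if $U$ is irreducible.*

*Proof.* Write $\mathbb C[W^a]=\mathbb C[y_1^{\pm1},\dots,y_d^{\pm1}]\rtimes\Gamma$. Let $N$ be a module generated by a finite-dimensional $\Gamma$-stable subspace $U$. The Rees module $\bigoplus_k\mathbb C[y_1,\dots,y_d]_{\le k}U$ is a finitely generated graded module over $\mathbb C[y_0,\dots,y_d]\rtimes\Gamma$. By the theorems of Hilbert and Maschke, it has a finite graded resolution by modules induced from $\Gamma$. Setting $y_0=1$ and inverting the other $y_i$ is exact on graded modules. This gives a finite resolution of $N$ by modules $P_{U'}$.

The derived fibre at $y=(1,\dots,1)$ sends $P_U$ to $U$, which proves injectivity on $K_0$. A nonzero summand of $P_U$ is a vector bundle on a connected torus, so its fibre is a nonzero summand of $U$. This gives the last claim. ∎

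### 7.3. The objects of Gorsky and Neguț

Let $(m,n)$ be arbitrary and put $e=\gcd(m,n)$. The group $S_e$ of [GN] is the centralizer of $\omega^m$ in the parabolic subgroup generated by $\{s_i:e\nmid i\}$. It acts on $\mathrm{Tr}R_{\omega^m}$ through the classes $[\sigma_u]$, and $\bar E_{m,n}$ is the image of its sign idempotent. A different normalization of Rouquier complexes may twist this action by the sign character; the argument below works equally for that convention.

Consider first a product $\bar E=\bar E_{m_1,n_1}\star\dots\star\bar E_{m_k,n_k}$ with weakly *decreasing* slopes. Apply Lemma 6.2 to $L'=\prod\widetilde S_{n_j}$, to $a'=(\omega^{m_j})_j$, and to the union of the parabolic subsets just described. We obtain a standard pair $(I,b)$. It identifies $\bar E$, up to a grading shift, with the summand of $\mathrm{Tr}\,\Delta_b$ cut out by the sign character of a subgroup
$$\Gamma'\cong\prod_jS_{\gcd(m_j,n_j)}\subset W_I\cap W^b .$$
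This subgroup acts through the classes $[\sigma_v]=[j_v^b]$.

Let $\mathcal O$ be the class of $b$. Using (6), transport $\Gamma'$ into $W^a=\mathbb Z^d\rtimes\Gamma$. Its action on cycles shows that it projects isomorphically onto the Young subgroup of $\Gamma$ with blocks of sizes $\gcd(m_j,n_j)$. Since $\mathbb Z^d$ is a permutation module, $H^1(\Gamma',\mathbb Z^d)=0$. So $\Gamma'$ is conjugate in $W^a$ to that Young subgroup, and
$$\bar E\cong P_U,\qquad U=\mathrm{Ind}_{\Gamma'}^{\Gamma}\mathrm{sgn},$$
up to a grading shift.

Every straight class and every Young subgroup arise in this way. The representations $\mathrm{Ind}_{\Gamma'}^{\Gamma}\mathrm{sgn}$, indexed by Young subgroups up to conjugacy, are unitriangular in the irreducible representations. They therefore form a basis of $K_0(\mathrm{Rep}\,\Gamma)$. By induction along the triangular order, the corresponding modules generate every $P_U$ under cones. Such an induced representation is irreducible exactly when $\Gamma'=\Gamma$, that is, when the slopes are distinct.

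Theorem A, part 1 and Lemma 7.2 now prove parts 2 and 3 for decreasing slopes.

Finally, taking duals is an equivalence of $\mathcal H$ with itself that reverses both morphisms and tensor products. The definition of $C(X,Y)$ is invariant under this double reversal, so we obtain an exact anti-autoequivalence of $\mathcal T(W)$. It sends $\mathrm{Tr}F_\beta$ to $\mathrm{Tr}F_{\beta^{-1}}$ and $[\gamma]$ to $[\gamma^{-1}]$. Hence it sends $\bar E_{m_1,n_1}\star\dots\star\bar E_{m_k,n_k}$ to $\bar E_{-m_1,n_1}\star\dots\star\bar E_{-m_k,n_k}$. This exchanges decreasing and increasing slopes, and proves parts 2 and 3 as stated. ∎
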